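# The aspherical strata of abelian differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Zorich conjectured that every connected component of a stratum of holomorphic abelian differentials is an orbifold $K(\pi,1)$. We determine, in every genus, exactly when this holds. The aspherical components are the hyperelliptic ones and the three components attached to the root systems $E_6,E_7,E_8$. Every other component has a higher homotopy group of infinite rank. For quadratic differentials of genus at least five, only the hyperelliptic components are aspherical.

## 1. Introduction

For a partition $\mu=(m_1,\dots,m_n)$ of $2g-2$, with $g\ge2$, let $\mathcal H(\mu)$ be the moduli space of abelian differentials with zeros of orders $m_i$. It is a complex orbifold of dimension $2g+n-1$. For nonzero integers $m_i\ge-1$ with sum $4g-4$, let $\mathcal Q(\mu)$ be the corresponding space of quadratic differentials that are not global squares. It has dimension $2g+n-2$. The prefix $\mathbb P$ denotes the quotient by scaling. Homotopy groups and coverings are taken in the orbifold sense.

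The conjecture of Kontsevich and Zorich [KZ97], as formulated in [LM], says that every component of $\mathbb P\mathcal H(\mu)$ is aspherical, with fundamental group commensurable with a mapping class group. The version for quadratic differentials is attributed to Kontsevich in [La].

### Previous results

- The hyperelliptic components satisfy the conjecture. Up to finite covers, their projectivizations are moduli spaces of pointed rational curves.
- Looijenga and Mondello [LM], using Deligne's theorem [De], showed that $\mathbb P\mathcal H^{\rm odd}(4)$ and $\mathbb P\mathcal H(3,1)$ are aspherical. Their fundamental groups are the Artin groups of types $E_6$ and $E_7$ modulo their centres. Giannini [Gi] proved the same for $\mathbb P\mathcal H^{\rm even}(6)$ and $E_8$; see also [Lö].
- Chen, Huang, Qiu and Yu found non-aspherical strata of meromorphic and quadratic differentials in genus one [CHQY1], and then the first holomorphic counterexamples [CHQY2]. Their Smith-theoretic method applies to components containing canonical covers of certain genus-one $k$-differentials. These include $\mathcal H(1^{2g-2})$ for $g\ge3$, $\mathcal H^{\rm odd}(2,2)$, $\mathcal H^{\rm odd}(6)$ and $\mathcal H^{\rm even}(8)$. They also announce preliminary proofs with R. Yang, still being verified, for all non-hyperelliptic components of large genus.

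### New results

We answer the asphericity question for all strata of holomorphic abelian differentials.

**Theorem A.** *Let $\mathcal H$ be a connected component of a stratum of holomorphic abelian differentials of genus $g\ge2$, and let $d=\dim_{\mathbb C}\mathcal H$. Then $\mathcal H$, or equivalently $\mathbb P\mathcal H$, is aspherical if and only if $\mathcal H$ is hyperelliptic or is one of*
$$\mathcal H^{\rm odd}(4),\qquad \mathcal H(3,1),\qquad \mathcal H^{\rm even}(6).$$
*In every other case, $\pi_1(\mathcal H)$ contains $\mathbb Z^{d+1}$, and $\pi_j(\mathcal H)\otimes\mathbb Q$ is infinite-dimensional for some $2\le j\le d$.*

The "if" part consists of the results recalled above. We prove the rest, independently of [CHQY2].

**Theorem B.** *A component of a stratum $\mathcal Q(\mu)$ of genus $g\ge5$ is aspherical if and only if it is hyperelliptic. The last sentence of Theorem A holds for all the other components of these strata.*

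**Corollary C.** *The full Kontsevich–Zorich conjecture, asphericity together with commensurability, holds for a component of $\mathbb P\mathcal H(\mu)$ if and only if that component is hyperelliptic.*

We do not decide commensurability on its own for the non-aspherical components. It is known to fail for the principal strata of genus at least seven [CHQY2].

### Method

We show that a covering of a stratum is Stein whenever its monodromy consists of multitwists about a fixed multicurve (§3). Consequently, an aspherical stratum of dimension $d$ cannot carry $d+1$ commuting loops whose monodromies are independent multitwists.

The number of such loops is superadditive under gluing (§4). An explicit construction gives eight of them in a seven-dimensional stratum (§5). Splitting a zero, or merging two zeros across a new handle, adds one dimension and one loop. These two operations reach every remaining component (§6). The argument does not require knowing the fundamental group of any of the non-aspherical strata.

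The extra loop comes from a generic section of a hyperplane arrangement. Such sections are a known source of non-asphericity [DP], and their large abelian subgroups were used in genus one in [CHQY1]. Our gluing is a smooth version of plumbing under the global residue condition of [BCGGM]. The two operations are variants of the surgeries of [KZ03].

### The classification of components

We use the following results.

**Abelian differentials** [KZ03]. In genus two, both strata are connected and hyperelliptic. In genus three, each stratum has exactly one non-hyperelliptic component. For $g\ge4$, a stratum has exactly one non-hyperelliptic component if some $m_i$ is odd, and exactly two if all $m_i$ are even. In the latter case they are distinguished by the parity
$$\sum_{i=1}^g(\operatorname{ind}a_i+1)(\operatorname{ind}b_i+1)\pmod 2. \tag{1}$$
Here $a_i,b_i$ is a geometric symplectic basis avoiding the zeros, and $\operatorname{ind}$ is the turning number in the flat structure.

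**Quadratic differentials** [La]. For $g\ge5$, each $\mathcal Q(\mu)$ has exactly one non-hyperelliptic component. The hyperelliptic components come from genus-zero strata by a double cover construction, and so are aspherical.

## 2. Twist rank

Let $k\in\{1,2\}$. Consider a meromorphic $k$-differential $\omega$ on a compact, possibly disconnected Riemann surface, with labelled marked points that include all zeros and poles. We assume that each component, punctured at its marked points, has negative Euler characteristic. We also assume that no marked point has order $-k$.

A marked point of order $m$ has *exponent* $\kappa=1+m/k$. We call it a *cone point* if $\kappa>0$ and an *end* if $\kappa<0$. A *prong* at the point is a tangent vector $\partial/\partial z$, where $z$ is a local coordinate centred there such that
$$\omega=(1+O(z))\,\bigl(d(z^\kappa)\bigr)^k .$$
There are $k|\kappa|$ prongs, and they differ by roots of unity. At a cone point, a prong determines a unique *normal coordinate*, in which $\omega=(d(z^\kappa))^k$ exactly.

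A *pronged family* is a holomorphic family of such differentials, with constant orders and a prong at every marked point, over a connected complex manifold $B$. A family with constant orders becomes pronged after passing to a finite cover of its base.

Replace each marked point by its circle of tangent directions. This gives a bundle of compact surfaces $S$ whose boundary is trivialized by the prongs. We obtain a monodromy homomorphism
$$\rho:\pi_1(B)\longrightarrow\operatorname{Mod}(S),$$
where mapping classes fix $\partial S$ pointwise.

A *multicurve* $\Lambda$ is a set of disjoint, pairwise non-isotopic, homotopically nontrivial simple closed curves in $S$. Boundary-parallel curves are allowed. We use two standard facts [FM, Chapter 3].

- The Dehn twists about $\Lambda$ generate a free abelian group $\mathbb Z^\Lambda\subset\operatorname{Mod}(S)$.
- The kernel of the map from $\operatorname{Mod}(S)$ to the mapping class group of the punctured surface is generated by the boundary twists.

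Let $\Lambda^+\subset\Lambda$ consist of the curves that are not parallel to the boundary circle of an end.

**Definition.** The *twist rank* $\operatorname{tr}(B)$ of a pronged family is the largest $r$ for which there are a homomorphism $\phi:\mathbb Z^r\to\pi_1(B)$ and a multicurve $\Lambda$ such that $\rho\phi(\mathbb Z^r)\subset\mathbb Z^\Lambda$ and the composite
$$\mathbb Z^r\xrightarrow{\ \rho\phi\ }\mathbb Z^\Lambda\longrightarrow\mathbb Z^{\Lambda^+}$$
is injective.

Multiplying a prong by a constant root of unity, so as to get another prong, does not change the twist rank. The disjoint union of two families, over the product of their bases, has twist rank at least the sum of their twist ranks.

**Example 2.1 (rotation).** Fix a pronged differential $\omega$, and consider $t\omega$ for $t\in\mathbb C^*$. A prong $v$ at a point of exponent $\kappa$ becomes $t^{-1/(k\kappa)}v$. Suppose that $t$ winds $N\ne0$ times and all prongs return to their initial values. The monodromy is then a product of boundary twists with the nonzero exponents $\pm N/(k\kappa)$. If there is a cone point, this family therefore has twist rank at least one.

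**Example 2.2.** Consider the tori
$$\bigl(\mathbb C/(\mathbb Z+\tau\mathbb Z),\ t\,dz^k\bigr),\qquad \operatorname{Im}\tau>0,\quad \tau \bmod \mathbb Z,\quad t\in\mathbb C^*,$$
marked at the origin, and the pillowcases
$$\Bigl(\mathbb P^1,\ \frac{t\,dx^2}{x(x-1)(x-u)}\Bigr),\qquad 0<|u|<1,\quad t\in\mathbb C^*.$$
The tori have one cone point of exponent $1$. The pillowcases have four of exponent $1/2$. Both bases have fundamental group $\mathbb Z^2$. On the punctured surface, the first generator gives a Dehn twist about a non-peripheral curve. The second generator is a rotation. So both families, once pronged, have twist rank two.

Now let $\mathcal H$ be a component of some $\mathcal H(\mu)$ or $\mathcal Q(\mu)$ of genus at least two. Labelling the singularities and choosing prongs gives a finite covering of $\mathcal H$. This covering is a manifold, because a finite-order automorphism fixing a nonzero tangent vector is trivial. We call its components $\widehat{\mathcal H}$ *pronged components*. Each carries a pronged family without ends.

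**Definition.** The component $\mathcal H$ is *excessive* if $\operatorname{tr}(\widehat{\mathcal H})>\dim_{\mathbb C}\mathcal H$ for some pronged component $\widehat{\mathcal H}$ over it.

## 3. Stein coverings

We use repeatedly that a covering of a Stein manifold is Stein [St]. Let $\mathcal T_{g,n}$ be the Teichmüller space of a closed surface $\Sigma$ of genus $g\ge2$ with marked points $p_1,\dots,p_n$. The next lemma rests on a pointed version of Hejhal's theorem that Schottky space is a domain of holomorphy [He].

**Lemma 3.1.** *Let $G\subset\operatorname{Mod}_{g,n}$ be generated by the twists about a finite set $\Lambda$ of disjoint simple closed curves in $\Sigma\setminus\{p_1,\dots,p_n\}$. Then $\mathcal T_{g,n}/G$ is a Stein manifold.*

*Proof.* The group $G$ is torsion-free, so it acts freely.

Forget the marked points, and extend the essential isotopy classes in $\Lambda$ to a pants decomposition of $\Sigma$. This gives a handlebody with boundary $\Sigma$ in which every curve of $\Lambda$ bounds a disc. Its fundamental group is the free group $F_g$. Let $\Sigma'\to\Sigma$ be the associated regular $F_g$-covering, and choose a lift $p_i'$ of each $p_i$.

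Given a complex structure on $\Sigma$, Koebe's retrosection theorem identifies $\Sigma'$ equivariantly with the domain of discontinuity $\Omega(\sigma)$ of a marked Schottky group $\sigma:F_g\to\mathrm{PSL}_2(\mathbb C)$. The identification is unique once three fixed points of the generators are normalized to $0,1,\infty$. With this normalization $\Omega(\sigma)\subset\mathbb C$. The normalized marked Schottky groups form a domain $\mathcal S_g\subset\mathbb C^{3g-3}$, and $\mathcal T_g\to\mathcal S_g$ is a holomorphic covering [Be2, He].

Recording also the positions of the $p_i'$ gives a holomorphic map $\Phi$ from $\mathcal T_{g,n}$ to the open set
$$W=\{(\sigma,u_1,\dots,u_n): u_i\in\Omega(\sigma)\text{ lie in distinct orbits}\}\subset\mathbb C^{3g-3+n}.$$
The quotient $W/F_g^n$ is the bundle of configurations of $n$ points in the fibres of the universal curve over $\mathcal S_g$. Its pullback to $\mathcal T_g$ has universal cover $\mathcal T_{g,n}$ [Be1]. Hence $\Phi$ is a covering onto a component $D$ of $W$.

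By Royden's theorem, the Kobayashi metric of $\mathcal T_{g,n}$ is the Teichmüller metric, which is complete [Ga]. Complete hyperbolicity descends along coverings, and a complete hyperbolic domain in $\mathbb C^N$ is pseudoconvex [Kob, Chapters 3 and 5]. So $D$ is Stein.

Every curve $c\in\Lambda$ lifts to closed curves in $\Sigma'$, each mapping homeomorphically to $c$. The twist about $c$ therefore lifts to the simultaneous twist about all these curves. This lift commutes with $F_g$ and fixes each $p_i'$. Thus $\Phi$ is $G$-invariant, and $\mathcal T_{g,n}/G$ is a covering of $D$. ∎

**Proposition 3.2.** *Let $A\subset\pi_1(\widehat{\mathcal H})$ be a subgroup with $\rho(A)\subset\mathbb Z^\Lambda$ for some multicurve $\Lambda$. Then the covering $\widehat{\mathcal H}_A$ with fundamental group $A$ is Stein.*

*Proof.* Let $G$ be the image of $\mathbb Z^\Lambda$ in $\operatorname{Mod}_{g,n}$. Let $Z\to\widehat{\mathcal H}$ be the pullback of the orbifold covering $\mathcal T_{g,n}/G\to\mathcal M_{g,n}$. Since $\widehat{\mathcal H}_A$ covers a component of $Z$, it suffices to show that $Z$ is Stein.

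Let $L_i$ be the line bundle on $\mathcal T_{g,n}/G$ of tangent vectors at $p_i$. Let $E$ be the space of tuples of nonzero vectors $v_i\in L_i$. It embeds as a closed submanifold of the vector bundle $\bigoplus_i(L_i\oplus L_i^{-1})$, so it is Stein by Lemma 3.1.

Forgetting the differential, but keeping its prongs, defines a holomorphic map $Z\to E$. This map is injective, since the divisor determines the differential up to scale and one prong determines the scale.

The map is also proper. Suppose a sequence in $Z$ has convergent image. After passing to a subsequence, the projective classes of the differentials converge. The limit has order at least $m_i$ at $p_i$, and hence exactly $m_i$ by counting degrees. Convergence of the prongs then gives convergence of the scales.

Thus $Z\to E$ is finite, and $Z$ is Stein. ∎

**Proposition 3.3.** *Let $\mathcal H$ be excessive, of dimension $d$. Then $\pi_1(\mathcal H)$ contains $\mathbb Z^{d+1}$, and $\pi_j(\mathcal H)\otimes\mathbb Q$ is infinite-dimensional for some $2\le j\le d$. In particular, neither $\mathcal H$ nor $\mathbb P\mathcal H$ is aspherical.*

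*Proof.* By definition there is a subgroup $A\cong\mathbb Z^{d+1}$ of $\pi_1(\widehat{\mathcal H})$ to which Proposition 3.2 applies. Let $U$ be the universal cover of $\widehat{\mathcal H}$. Both $U$ and $U/A$ are Stein, so both have the homotopy type of a CW complex of dimension at most $d$ [AF]. Already this shows that $U$ is not contractible, since otherwise $U/A$ would be homotopy equivalent to a $(d+1)$-torus.

Suppose that $\pi_j(U)\otimes\mathbb Q$ is finite-dimensional for all $2\le j\le d$. The Postnikov tower shows that $H_j(U;\mathbb Q)$ is finite-dimensional for $j\le d$, and it vanishes for $j>d$. Let $q\ge0$ be maximal with $V=H_q(U;\mathbb Q)\ne0$. Consider the spectral sequence
$$E^2_{p,j}=H_p\bigl(A;H_j(U;\mathbb Q)\otimes V^*\bigr)\ \Longrightarrow\ H_{p+j}(U/A;V^*).$$
It vanishes for $p>d+1$ and for $j>q$, so its corner term survives. By Poincaré duality for $A$, that term is
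$$E^2_{d+1,q}\cong(V\otimes V^*)^A.$$
It is nonzero, since it contains the identity of $V$. So $U/A$ has nonzero homology with local coefficients in degree $d+1+q$, a contradiction.

Finally, $\mathcal H\to\mathbb P\mathcal H$ is a $\mathbb C^*$-bundle, so it is injective on $\pi_j$ for $j\ge2$. ∎

## 4. Gluing

Let $(X,\omega)$ and $(Y,\eta)$ be pronged families of $k$-differentials over $B_1$ and $B_2$. Suppose that $X$ has no ends. Let $y_1,\dots,y_s$ be all the ends of $Y$, with exponents $-\kappa_1,\dots,-\kappa_s$. Let $x_1,\dots,x_s$ be distinct cone points of $X$, with exponents $\kappa_1,\dots,\kappa_s$.

Assume that joining each $x_j$ to $y_j$ gives a connected surface of genus at least two. Let $\mu$ list the orders of the remaining marked points, which we assume nonzero. We impose the following residue condition for all parameter values.

**(R)** If $k=1$, then $\sum_{x_j\in X'}\operatorname{Res}_{y_j}\eta=0$ for each component $X'$ of $X$. If $k=2$, then $\operatorname{Res}_{y_j}\sqrt\eta=0$ whenever $x_j$ lies on a component of $X$ on which $\omega$ is a global square.

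When $k=2$, we also assume that $\omega$ is not a global square on at least one component of $X$.

**Proposition 4.1.** *Under these assumptions, $\mathcal H(\mu)$ (for $k=1$) or $\mathcal Q(\mu)$ (for $k=2$) has a pronged component of twist rank at least $\operatorname{tr}(B_1)+\operatorname{tr}(B_2)$.*

*Proof.* Put $r_i=\operatorname{tr}(B_i)$, realized by a homomorphism $\phi_i$ and a multicurve $\Lambda_i$. Choose a relatively compact connected open set $U_i\subset B_i$ containing loops for the generators and null-homotopies of their commutators. Then $\phi_i$ lifts to $\mathbb Z^{r_i}\to\pi_1(U_i)$. We construct a glued family over $U_1\times U_2$. All estimates below are uniform on this set. First let $k=1$.

*Step 1: coordinates.* Let $z_j$ be the normal coordinate at $x_j$. Choose a coordinate $1/w_j$ centred at $y_j$ whose coordinate vector there is the prong. This is a convex condition on germs, so a partition of unity on $B_2$ lets us choose $w_j$ smoothly in the parameters. Integrating the Laurent series term by term gives
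$$\eta=d(w_j^{\kappa_j})+c_j\frac{dw_j}{w_j}+dh_j,\qquad h_j=O(|w_j|^{\kappa_j-1}), \tag{2}$$
where $c_j=-\operatorname{Res}_{y_j}\eta$.

*Step 2: a correction form.* For small $\delta>0$ there is a smooth closed $1$-form $\xi$ on $X\setminus\{x_1,\dots,x_s\}$ that equals $c_j\,dz_j/z_j$ on $0<|z_j|<2\delta$ and vanishes on small discs about the other marked points.

To construct it, extend the prescribed forms by cutoff functions to a form $\xi_0$. Then $d\xi_0$ is compactly supported in the complement of the closed discs. By Stokes' theorem and (R), its integral over each component is zero. Hence $d\xi_0=d\beta$ for some $\beta$ compactly supported in that complement. Put $\xi=\xi_0-\beta$.

Locally on the base, trivialize the family compatibly with the normal coordinates, and choose $\xi$ linearly in $(c_j)$. The conditions on $\xi$ are affine, so a partition of unity makes it depend smoothly on all parameters.

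*Step 3: the glued differential.* For small $\varepsilon>0$, remove the discs $|z_j|\le\delta/2$ from $X$ and the discs $|w_j|\ge2\delta\varepsilon^{-1/\kappa_j}$ from $Y$. Glue what remains along the annuli
$$N_j=\{\delta/2<|z_j|<2\delta\}\qquad\text{by}\qquad z_j=\varepsilon^{1/\kappa_j}w_j .$$
On $N_j$, equation (2) becomes
$$\varepsilon\eta=\omega+\varepsilon\xi+dH_j,\qquad H_j=\varepsilon\,h_j(\varepsilon^{-1/\kappa_j}z_j).$$
Here $H_j=O(\varepsilon^{1/\kappa_j})$ in the $C^1$ norm. Fix a cutoff $\chi(|z_j|)$ equal to $1$ near the inner boundary of $N_j$ and to $0$ near the outer boundary. Define a closed $1$-form
$$\alpha=\begin{cases}\omega+\varepsilon\xi&\text{on the $X$ side,}\\ \omega+\varepsilon\xi+d(\chi H_j)&\text{on }N_j,\\ \varepsilon\eta&\text{on the $Y$ side.}\end{cases}$$

Near each remaining marked point, $\alpha$ equals $\omega$ or $\varepsilon\eta$. On the $X$ side and on the annuli, $\alpha$ converges uniformly to $\omega$ as $\varepsilon\to0$. So for small $\varepsilon$ we have $\sqrt{-1}\,\alpha\wedge\bar\alpha>0$ away from the marked points. The local primitives of $\alpha$ therefore define a complex structure for which $\alpha$ is a holomorphic differential of type $\mu$.

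This differential inherits prongs, those from $Y$ being rescaled by positive constants. The complex structures vary smoothly with the parameters. We obtain a continuous map from $U_1\times U_2$ to a pronged component $\widehat{\mathcal H}$.

*Step 4: the case $k=2$.* Apply Steps 1–3 to $\sqrt\omega$ and $\sqrt\eta$. These are closed $1$-forms with values in flat line bundles of holonomy $\pm1$. We identify the bundles on $N_j$ by matching the leading terms $d(z_j^{\kappa_j})$ and $\varepsilon\,d(w_j^{\kappa_j})$. Expansion (2) holds for $\sqrt\eta$, with $c_j=0$ if $\kappa_j\notin\mathbb Z$.

On a component where $\omega$ is a square, (R) lets us take $\xi=0$. On any other component the flat bundle is nontrivial. Its group $H_c^2$ then vanishes by Poincaré duality, so $\beta$ exists with no condition on the $c_j$. The estimates are unchanged, and $\alpha^2$ is the required quadratic differential. It is not a square, because its holonomy on the $X$ side is that of $\omega$.

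*Step 5: monodromy.* The gluing identifies $\arg z_j$ with $\arg w_j$, so it respects the boundary trivializations. The glued surface bundle is thus the union of the two given bundles along these boundary circles. The monodromy of a pair of loops is the product of their monodromies, each extended by the identity.

Hence $\mathbb Z^{r_1}\times\mathbb Z^{r_2}\to\pi_1(\widehat{\mathcal H})$ has monodromy in $\mathbb Z^\Lambda$, where $\Lambda$ is $\Lambda_1\cup\Lambda_2$ with parallel curves identified. All pieces have negative Euler characteristic, so the curves of $\Lambda_1\sqcup\Lambda_2^+$ remain nontrivial and pairwise non-isotopic.

Suppose $(u_1,u_2)\in\mathbb Z^{r_1}\times\mathbb Z^{r_2}$ has trivial monodromy. The coordinates indexed by $\Lambda_2^+$ show that $u_2=0$. Those indexed by $\Lambda_1$ then show that $u_1=0$. ∎

## 5. Two excessive components

Put
$$M=\{f\in\mathbb C^4: f_j\ne0,\ f_i\ne f_j\text{ for }i\ne j\},\qquad M_0=M\cap\{f_1+f_2+f_3+f_4=0\}.$$

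**Lemma 5.1.** *The inclusion $M_0\subset M$ induces an isomorphism on fundamental groups.*

*Proof.* The projectivization $\mathbb PM$ is the complement of ten planes in $\mathbb P^3$. Every nonempty intersection of these planes contains a point whose coordinates all lie in $\{0,1\}$, and $\sum f_j\ne0$ at such a point. So the plane $\sum f_j=0$ contains none of these linear subspaces, and is transverse to all of them.

The Zariski–Lefschetz theorem [HL] says that, for an arrangement in $\mathbb P^N$ with $N\ge3$, a hyperplane transverse to all its intersections induces an isomorphism on fundamental groups of complements; see also [DP]. Hence $\pi_1(\mathbb PM_0)\cong\pi_1(\mathbb PM)$. The coordinate $f_1$ gives compatible splittings $M=\mathbb C^*\times\mathbb PM$ and $M_0=\mathbb C^*\times\mathbb PM_0$. ∎

Write $P_f(x)=\prod_{j=1}^4(x-f_j)$, and consider two families over $M$.

**(a)** The abelian differential $\eta_f=x^2\,dx/y$ on the genus-one curve $y^2=P_f(x)$. It has two double zeros over $x=0$, and two ends of exponent $-1$ over $x=\infty$.

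**(b)** The quadratic differential $\eta_f=x^{12}\,dx^2/P_f(x)^3$ on $\mathbb P^1$. It has a zero of order $12$ at $0$, four ends of exponent $-1/2$ at the $f_j$, and one end of exponent $-1$ at $\infty$.

Near $x=\infty$ we have, in the two cases respectively,
$$\eta_f=\pm\Bigl(1+\frac{\sum f_j}{2x}+O(x^{-2})\Bigr)dx,\qquad \sqrt{\eta_f}=\pm\Bigl(1+\frac{3\sum f_j}{2x}+O(x^{-2})\Bigr)dx .$$
So the residues over $\infty$ vanish exactly on $M_0$.

In either case, let $M'\to M$ be a connected finite cover over which the family is pronged, and let $M_0'$ be the preimage of $M_0$. By Lemma 5.1, $M_0'$ is connected and $\pi_1(M_0')\cong\pi_1(M')$.

**Lemma 5.2.** *For both families, $\operatorname{tr}(M_0')\ge4$.*

*Proof.* Twist rank depends only on the fundamental group and its monodromy, so we may work over $M'$. The torus $\{|f_j|=j\}\subset M$ gives a homomorphism $\mathbb Z^4\to\pi_1(M)$. It sends $(n_1,\dots,n_4)$ to the loop
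$$f_j(t)=j\,e^{2\pi\sqrt{-1}\,n_jt},\qquad 0\le t\le1 .$$
Let $A\subset(2\mathbb Z)^4$ be a finite-index subgroup whose loops lift to $M'$.

This motion of points is induced by the isotopy $x\mapsto x\,e^{2\pi\sqrt{-1}\,t\,\nu(|x|)}$. Here $\nu$ is a smooth function with $\nu(j)=n_j$, locally constant outside small neighbourhoods of $3/2$, $5/2$ and $7/2$. Let $\gamma_j$ be the circle $|x|=j+\frac12$, and put $e_j=n_{j+1}-n_j$ for $j=1,2,3$. Up to the sign convention for twists, the monodromy on the sphere punctured at $0,f_1,\dots,f_4,\infty$ is
$$T_{\gamma_1}^{e_1}\,T_{\gamma_2}^{e_2}\,T_{\gamma_3}^{e_3}.$$
The three circles form a pants decomposition. This gives the monodromy of (b) modulo boundary twists.

In case (a), the circles $\gamma_1,\gamma_3$ have connected preimages $\tilde\gamma_1,\tilde\gamma_3$, while $\gamma_2$ has two preimages $\gamma_2',\gamma_2''$. These four curves form a pants decomposition of the four-punctured torus. The monodromy is the lift of the map above that fixes the marked points, namely
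$$T_{\tilde\gamma_1}^{e_1/2}\,(T_{\gamma_2'}T_{\gamma_2''})^{e_2}\,T_{\tilde\gamma_3}^{e_3/2}.$$

In both cases, then, $\rho(A)\subset\mathbb Z^\Lambda$, where $\Lambda$ consists of the pants curves and the boundary curves. An element of the kernel of $A\to\mathbb Z^{\Lambda^+}$ must have $n_1=n_2=n_3=n_4$.

Such a loop has the form $\lambda(t)f$, where $\lambda$ winds $n_1$ times. The substitution $x\mapsto\lambda x$, together with $y\mapsto\lambda^2y$ in case (a), identifies $\eta_{\lambda f}$ with $\lambda^k\eta_f$. By Example 2.1, the twist about the boundary circle of a zero is nontrivial unless $n_1=0$. That circle belongs to $\Lambda^+$, so $A\to\mathbb Z^{\Lambda^+}$ is injective. ∎

Imposing the residue condition has lowered the dimension from four to three, but all four commuting loops survive.

**Proposition 5.3.** *Each of $\mathcal H(2,2)$ and $\mathcal Q(12)$ has an excessive component.*

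*Proof.* Both strata have dimension seven.

For $\mathcal H(2,2)$, let $Y$ be family (a) over $M_0'$. Let $X$ consist of two independently varying tori from Example 2.2, and attach one to each end of $Y$. The result has genus three and two double zeros.

For $\mathcal Q(12)$, let $Y$ be family (b) over $M_0'$. Let $X$ consist of a torus and a pillowcase from Example 2.2. Attach the torus at $\infty$, and the four cone points of the pillowcase at the $f_j$. The result has genus four and one zero, of order $12$.

In both cases (R) holds, because the residues over $\infty$ vanish. Proposition 4.1 gives twist rank at least $2+2+4=8$. ∎

## 6. Proofs of Theorems A and B

**Lemma 6.1.** *Let $\mathcal H$ be an excessive component of a stratum of $k$-differentials of genus $g$. Each of the following operations on its orders yields a stratum with an excessive component.*

1. *Splitting: replace an order $a+b$ by two nonzero orders $a,b>-k$. The genus is unchanged.*
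2. *Merging: replace two orders $a,b$ by the single order $a+b+2k$. The genus becomes $g+1$.*

*Suppose moreover that $k=1$ and all the resulting orders are even. In (1), there is an excessive component with the same parity as $\mathcal H$. In (2), if $a$ and $b$ are odd, there are excessive components of both parities.*

*Proof.* Apply Proposition 4.1 with $X$ the family over a pronged component $\widehat{\mathcal H}$ of twist rank greater than $\dim\mathcal H$. For $Y$, take the rotation family of Example 2.1 of the following differential on $\mathbb P^1$, in cases (1) and (2) respectively:
$$x^a(x-1)^b\,dx^k,\qquad\qquad x^{-a-2k}(x-1)^{-b-2k}\,dx^k .$$
The first has one end, at $\infty$, matching a cone point of order $a+b$. The second has two ends, matching cone points of orders $a$ and $b$, and a zero of order $a+b+2k$ at $\infty$.

Since $X$ is connected, (R) follows from the residue theorem when $k=1$. It is vacuous when $k=2$. Each operation raises the dimension by exactly one and the twist rank by at least one. So the resulting component is excessive.

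For the parity statements, fix one pair of fibres. Choose a geometric symplectic basis of $X$ avoiding the marked points and the gluing discs. For small $\varepsilon$, its curves have the same turning numbers for $\alpha$ as for $\omega$. In case (1) they form a symplectic basis of the glued surface, so formula (1) shows that parity is preserved.

In case (2), complete the basis by two curves $u$ and $v$. The curve $u$ is the core of $N_1$. The curve $v$ crosses each of $N_1,N_2$ once and avoids the old basis. Since $a$ is odd, $\operatorname{ind}u=\pm(a+1)$ is even.

Repeat the gluing with the prong at $x_1$ multiplied by $e^{2\pi\sqrt{-1}/(a+1)}$. This again gives an excessive component. Outside $N_1$ we can keep the same form $\alpha$ and the same arcs of $v$. Inside $N_1$, the curve $v$ must now spiral through an additional angle $\pm2\pi/(a+1)$. There $\alpha$ is arbitrarily close to $d(z_1^{a+1})$, so the integer $\operatorname{ind}v$ changes by $\pm1$. All the other turning numbers are unchanged. Since $\operatorname{ind}u+1$ is odd, the parity (1) changes. ∎

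By repeated splitting, every stratum of genus $g$ is reached from the stratum of genus $g$ with a single zero. To see this, list the orders in decreasing order and split them off starting from the last. All the partial sums that occur are positive. If all the orders are even, so are all the partial sums.

**Proof of Theorem A.** By Proposition 3.3, it suffices to show that every component not listed in the theorem is excessive. The same proposition shows that an excessive component is neither hyperelliptic nor one of the three exceptional components, since those are aspherical. We combine this with the classification in §1. In genus two there is nothing to prove.

*Genus three.* The component in Proposition 5.3 must be $\mathcal H^{\rm odd}(2,2)$. Splitting shows that the connected strata $\mathcal H(2,1,1)$ and $\mathcal H(1,1,1,1)$ are excessive. The only other non-hyperelliptic components are $\mathcal H^{\rm odd}(4)$ and $\mathcal H(3,1)$.

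*Genus four.* Merging the zeros of $\mathcal H^{\rm odd}(2,2)$ gives an excessive component of $\mathcal H(6)$, which must be $\mathcal H^{\rm odd}(6)$. Splitting then gives an excessive component in every stratum of genus four. This settles all strata having a zero of odd order.

It remains to treat $\mathcal H(4,2)$ and $\mathcal H(2,2,2)$. Merging the two simple zeros of $\mathcal H(2,1,1)$ gives excessive components of $\mathcal H(4,2)$ of both parities. Splitting these gives both parities of $\mathcal H(2,2,2)$.

*Genus $g\ge5$.* By induction, the stratum $\mathcal H(2g-5,1)$ of genus $g-1\ge4$ is excessive. Merging its two zeros, which have odd orders, gives excessive components of $\mathcal H(2g-2)$ of both parities. Splitting gives an excessive component in every stratum of genus $g$, and one of each parity when all orders are even. By the classification, these are all the non-hyperelliptic components. ∎

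**Proof of Theorem B.** By Proposition 5.3, $\mathcal Q(12)$ has an excessive component. The operations
$$(4g-4)\ \longrightarrow\ (4g-5,1)\ \longrightarrow\ (4g)$$
show by induction that $\mathcal Q(4g-4)$ has one for every $g\ge4$. By splitting, so does every stratum $\mathcal Q(\mu)$ of genus $g\ge4$. An excessive component is not hyperelliptic, so for $g\ge5$ it is the unique non-hyperelliptic component. Proposition 3.3 completes the proof. ∎

## 7. The three exceptional components

Let $A(R)$ be the Artin group of type $R$, and put $G_n=A(E_n)/Z(A(E_n))$. Given Theorem A, Corollary C follows from the next proposition. Its $E_6$ case is attributed to Hamenstädt in [CP], and the use of the commensurator follows [CP].

**Proposition 7.1.** *For $n=6,7,8$, the group $G_n$ is not commensurable with the mapping class group of any connected orientable surface of finite type.*

*Proof.* Cumplido and Paris [CP] prove that $G_n$ embeds in its abstract commensurator, and that it is not commensurable with $A(A_n)/Z(A(A_n))$. The first fact implies that finite-index subgroups of $G_n$ have trivial centre. This excludes surfaces with boundary, whose boundary twists are central. So suppose that $G_n$ is commensurable with $\operatorname{Mod}_{h,s}$, for genus $h$ and $s$ punctures.

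By [De], a finite-index subgroup of $G_n$ has the projectivized reflection arrangement complement as a classifying space. This is an affine variety of dimension $n-1$, so $\operatorname{vcd}G_n\le n-1$.

On the other hand, take a chain of connected subdiagrams of $E_n$ with $1,2,\dots,n$ vertices. The squares of their Garside elements are pure and commute. They are independent, since each has linking number one with the reflection hyperplanes of its own subsystem and zero with the others. Hence $G_n$ contains $\mathbb Z^{n-1}$. So the virtual cohomological dimension of $G_n$ and the maximal rank of an abelian subgroup both equal $n-1\ge5$.

For $\operatorname{Mod}_{h,s}$, that maximal rank is $3h-3+s$ [BLM]. If $h\ge2$, the virtual cohomological dimension is $4h-4+s$ for $s>0$ and $4h-5$ for $s=0$ [Ha]. Comparing these numbers leaves only
$$(h,s)=(0,n+2)\qquad\text{or}\qquad(h,s)=(1,n-1).$$
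The first case is excluded, because $\operatorname{Mod}_{0,n+2}$ is commensurable with $A(A_n)/Z(A(A_n))$.

In the second case, the abstract commensurator is the extended mapping class group $\operatorname{Mod}^\pm_{1,n-1}$ [Kor], so $G_n$ embeds in this group. Consider the curves
$$y^3=x^4+x,\qquad y^3+x^3y+1=0,\qquad y^3=x^5+1,$$
with their canonical divisors at infinity. They define points of $\mathbb P\mathcal H^{\rm odd}(4)$, $\mathbb P\mathcal H(3,1)$ and $\mathbb P\mathcal H^{\rm even}(6)$, and have diagonal automorphisms of orders $9$, $9$ and $15$ respectively. Isotropy groups inject into the fundamental groups of these orbifolds. Thus $G_n$ has an element of order $9$ or $15$.

Its image in $\operatorname{Mod}^\pm_{1,n-1}$ has odd order, so it preserves orientation. By Nielsen realization, it is an automorphism of a genus-one curve preserving a set of $n-1$ points. An automorphism that is not a translation has order $2$, $3$, $4$ or $6$. So this one is a translation, and the group it generates acts freely. Its order then divides $n-1\le7$, a contradiction. ∎
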